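\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Spectral rigidity of compact symmetric spaces]{Symplectic Dolbeault operators and spectral rigidity of compact symmetric spaces}
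\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the symplectic Dolbeault operators given by the real polarization of a symmetric space of compact type, and we determine the image of the raising operator. Our first main result classifies the irreducible symmetric spaces of compact type that are rigid in the sense of Guillemin. They are exactly the reduced spaces whose restricted root system is not of type $A_r$ with $r\geq2$. Our second main result is that every irreducible reduced space, type $A_r$ included, is locally determined by its spectrum: a nearby metric with the same Laplace spectrum is isometric to the symmetric one. We also show that, on every reduced space, a symmetric form of any degree that integrates to zero over all closed geodesics is a symmetrized covariant derivative.
\end{abstract}

\section*{Introduction}

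The spectrum of the Laplacian does not determine a Riemannian metric in general, but one expects it to determine the most symmetric metrics at least locally. This is known for flat manifolds by Kuwabara \cite{Ku}, for round spheres by Tanno \cite{Ta}, and for hyperbolic manifolds by Sharafutdinov \cite{Sh}. Much less is known for symmetric spaces of compact type and higher rank. For a bi-invariant metric on a compact Lie group, Gordon, Schueth and Sutton \cite{GSS} proved spectral isolation within the class of left-invariant metrics.

\smallskip
Guillemin \cite{Gu} related the infinitesimal question to integral geometry. A symmetric $m$-form $h$ on a symmetric space $X$ of compact type satisfies the \emph{Guillemin condition} if
\[
\int_T h(a,\dots,a)=0
\]
for every maximal flat torus $T$ and every parallel vector field $a$ on $T$. He showed that the derivative of an isospectral deformation satisfies this condition. The space is \emph{rigid in the sense of Guillemin} if every symmetric $2$-form satisfying it is a Lie derivative of the metric. Such a space must be \emph{reduced}, that is, equal to its adjoint space (see \cite{Gr,GG04}). Every symmetric space of compact type covers a unique reduced one. Examples of reduced spaces are the Grassmannians of $p$-planes in $\mathbb K^{p+q}$ with $p\neq q$, and the compact simple Lie groups with trivial centre.

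\smallskip
The problem of deciding which spaces are rigid is the subject of the monograph of Gasqui and Goldschmidt \cite{GG04}. Rank one is due to Michel \cite{Mi} and Tsukamoto \cite{Ts}, and the Grassmannians are treated in \cite{GG04}. Gasqui and Goldschmidt later found that an invariant cubic form produces non-trivial solutions of the Guillemin condition; see \cite{GG07} and its companion papers. As far as we know, the general classification has remained open, as has the spectral rigidity of these last spaces.

\smallskip
We take the language of symplectic Dolbeault operators from the work of Ciubotaru, Liu, Mehdi and Prudhon \cite{CLMP}. They couple a representation to the oscillator module and split the symplectic Dirac operator into two Dolbeault operators $D^\pm$, which raise and lower the level. They then express the commutator through Casimir operators, and obtain an inequality at each level and, in the basic cases, an action of $\mathfrak{sl}_2$. We use the analogous operators for a real polarization, a case they leave aside. There $D^+$ is the symmetrized covariant derivative, so rigidity becomes a question about its image. The commutator controls the inverse of $D^+$ at each level, and along each restricted root an $\mathfrak{sl}_2$-relation lets us pass from one weight to the next.

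\smallskip
We first describe the image of $D^+$ (Theorem \ref{t:image}), using the invariant theory of Kostant and Rallis. It follows that on a reduced space the kernel of the geodesic X-ray transform consists of the symmetrized covariant derivatives, in every degree (Corollary \ref{c:xray}). For real and complex projective spaces this was proved by Bailey--Eastwood \cite{BE} and Eastwood--Goldschmidt \cite{EG}.

\smallskip
Our first main result, Theorem \ref{t:guillemin}, solves the classification problem. An irreducible symmetric space of compact type is rigid in the sense of Guillemin if and only if it is reduced and its restricted root system is not of type $A_r$, $r\geq2$. Thus the known obstructions are the only ones. The proof is an induction on weights that works for all spaces at once.

\smallskip
Our second main result, Theorem \ref{t:isolated}, returns to the spectrum. Every irreducible reduced space has a $C^\infty$-neighbourhood, in the space of all metrics, in which any isospectral metric is isometric to it. This includes type $A_r$, where the Guillemin condition is not sufficient. The missing information comes from inequivalent spherical representations that share a Laplace eigenvalue. We do not prove spectral isolation for spaces that are not reduced; see Remark \ref{r:covers}.

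\medskip
Section 1 recalls the facts about symmetric spaces and covariants that we need. Section 2 introduces the Dolbeault operators, computes their commutator, and determines the kernel and image of $D^+$. Section 3 treats the Guillemin condition, starting from the example of $\mathfrak{sl}_2$. Section 4 compares that condition with isospectrality and proves spectral isolation.

\section{Symmetric spaces and covariants}

Unless stated otherwise, $X=U/K_0$ is a reduced symmetric space of compact type, with metric $g_0$ and base point $o$. Thus $U$ is a compact adjoint group with an involution $\theta$, and $K_0=U^\theta$. We write $\fu=\fk_0\oplus\fp_0$, and we extend the metric of $\fp_0$ to an invariant inner product on $\fu$. The complexifications are $G$, $K=G^\theta$ and $\fg=\fk\oplus\fp$. A subscript $y$ denotes the centralizer of an element $y$.

Let $\fa_0\subset\fp_0$ be maximal abelian, of dimension $r$, with complexification $\fa$. Put
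\[
A=\exp\fa,\qquad M=Z_K(\fa),\qquad L=Z_G(\fa)=MA,\qquad T=\exp(\fa_0)\cdot o .
\]
Let $\Sigma$ be the set of restricted roots, $W$ its Weyl group, and $\rho$ the half sum of the positive roots with multiplicities. We shall work with the reduced root system and the lattice
\[
\Phi=\{2\alpha:\alpha\in\Sigma,\ \alpha/2\notin\Sigma\},\qquad Q=\ZZ\Phi .
\]
Since $G$ is adjoint, the character lattice of $A$ is $\ZZ\Sigma$. The group $A\cap K$ is the $2$-torsion of $A$, so $Q$ consists of the characters trivial on $A\cap K$. For $\mu\in Q$ we write $\mu^\perp=\{a\in\fa:\mu(a)=0\}$. In particular $0^\perp=\fa$.

Let $(\pi,V)$ be an irreducible representation of $U$. Consider the space
\[
\cM=\cM(V)=(V\otimes\CC[\fp])^K
\]
of $K$-equivariant polynomial maps $h:\fp\to V$. Its part of degree $m$ is denoted by $\cM^m$, and we call $m$ the \emph{level}. For $\xi\in V^*$ and $h\in\cM^m$, the function
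\[
h^\xi([x,y])=\langle\xi,\pi(x)h(y)\rangle\quad\text{on}\quad TX=U\times_{K_0}\fp_0
\]
is a symmetric $m$-form on $X$. By the Peter--Weyl theorem, the spaces $V^*\otimes\cM^m(V)$ are the isotypic components of the space of complex symmetric $m$-forms.

An element $h\in\cM$ is determined by its restriction to $\fa$, which takes values in $V^M$. We decompose this restriction into weight vectors for $A$:
\[
h(a)=\sum_{\mu\in Q}h_\mu(a)\qquad(a\in\fa).
\]
Only weights in $Q$ occur, because $A\cap K\subset M$.

\begin{lemma}\label{l:translate}
Let $h\in\cM^m$.
\begin{enumerate}
\item The forms $h^\xi$ all satisfy the Guillemin condition if and only if $h_0=0$.
\item If the forms $h^\xi$ all integrate to zero over the closed geodesics, then $h_\mu$ vanishes on $\mu^\perp$ whenever $\mu^\perp\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maximal flat tori are the translates of $T$, and the mean of $h^\xi(a,\dots,a)$ over $xT$ is $\langle\xi,\pi(x)h_0(a)\rangle$. This gives (1). If $a\ne0$ lies in the unit lattice of $T$, the mean of $h^\xi$ over the closed geodesic $\exp(ta)\cdot o$ is $\langle\xi,\sum_{\mu(a)=0}h_\mu(a)\rangle$. The summands lie in different weight spaces, so each vanishes. The lattice points of $\mu^\perp$ are Zariski dense in it.
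\end{proof}

Let $\cR=\CC[\fp]^K\simeq\CC[\fa]^W$, with homogeneous free generators $P_1,\dots,P_r$, and let $\chi:\fp\to\fa/W$ be the quotient map. An element $y\in\fp$ is \emph{regular} if $\dim\fp_y=r$.

\begin{theorem}[Kostant--Rallis \cite{KR}]\label{t:KR}
\begin{enumerate}
\item $\cM$ is a graded free $\cR$-module of finite rank.
\item Each fibre of $\chi$ is reduced, and its regular elements form a single dense $K$-orbit. The semisimple parts of the elements of a fibre are $K$-conjugate.
\item If $y$ is regular, the gradients $\nabla P_i(y)$ form a basis of $\fp_y$.
\item There is an $\mathfrak{sl}_2$-triple $(e,e^0,e^-)$ with $e^0\in\fk$ and $e,e^-\in\fp$, such that $e$ is regular and $w=e+e^-$ is the element of $\fa$ on which every simple restricted root equals $2$.
\end{enumerate}
\end{theorem}

We regard $\cM$ as a vector bundle on $\fa/W$. If $y$ is regular, then by (2) evaluation at $y$ identifies its fibre over $\chi(y)$ with a subspace
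\[
\cM_y\subset V^{K_y}.
\]
For regular $a\in\fa$ the fibre of $\chi$ is the closed orbit $K/M$, so that $\cM_a=V^M$.

\begin{lemma}\label{l:nilpotent}
The vectors of $V^{K_e}$ that are killed by $\fp_e$ form a space of dimension $\dim V^L$.
\end{lemma}

\begin{proof}
Let $\fs$ be the span of the triple and let $C=Z_G(\fs)$. We claim that $C\subset K$. An element $c\in C$ centralizes $w$, so $c=ma$ with $m\in M$ and $a\in A$. As $C$ is $\theta$-stable, $a^2=\theta(c)^{-1}c$ belongs to $C$. Now $w$ is the neutral element of another triple $(e',w,e'')$ spanning $\fs$. The $2$-eigenspace of $\operatorname{ad}w$ is the sum of the simple restricted root spaces, and it equals $[\operatorname{Lie}L,e']$. Hence $e'$ has a non-zero component in each of these spaces. Since $a^2$ fixes $e'$, all simple restricted roots are trivial on $a^2$. So $a^2=1$, and $c\in K$.

The group $C$ meets every component of $G_e$, and $\fg_e=\fk_e\oplus\fp_e$. The space in the statement is therefore $V^{G_e}$. The element $e$ is even, and $Z_G(e^0)$ is conjugate to $Z_G(w)=L$. For an even nilpotent element, the $G$-modules $\CC[G/G_e]$ and $\CC[G/Z_G(e^0)]$ are isomorphic \cite{BK,McG}. Thus $\dim V^{G_e}=\dim V^L$.
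\end{proof}

\section{Symplectic Dolbeault operators and a Parthasarathy formula}

\subsection{The operators of the real polarization}
Let $(Y_i)$ be an orthonormal basis of $\fp_0$, with coordinates $(y_i)$. The Weyl algebra of the symplectic space $\fp\oplus\fp^*$ acts on $\CC[\fp]$ through the operators $y_i$ and $\partial_i$. We give $\CC[\fp]$ the Fock inner product, for which $\partial_i$ is adjoint to $y_i$.

\begin{definition}
The \emph{symplectic Dolbeault operators} of $X$ are
\[
D^+=\sum_i\pi(Y_i)\otimes y_i,\qquad D^-=-\sum_i\pi(Y_i)\otimes\partial_i .
\]
\end{definition}

They preserve $\cM$, shift the level by $\pm1$, and are adjoint to each other. We have
\begin{equation}\label{e:Dplus}
(D^+f)(y)=\pi(y)f(y),\qquad (D^+f)_\mu=\mu\, f_\mu .
\end{equation}
So $D^+$ is $\cR$-linear, and on $TX$ it is the derivative along the geodesic flow. In other words, it is the symmetrized covariant derivative, and $D^-$ is a multiple of the divergence. A symmetric form in the image of $D^+$ will be called \emph{potential}. The potential $2$-forms are the Lie derivatives of $g_0$.

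\subsection{The commutator}
Let $(W_k)$ be an orthonormal basis of $\fk_0$, and let $\tau$ be the action of $\fk$ on $\CC[\fp]$. Put $\Omega_\fk=-\sum W_k^2$ and $\Omega_\fg=\Omega_\fk-\sum Y_i^2$.

\begin{proposition}\label{p:partha}
On $V\otimes\CC[\fp]$ we have
\[
[D^-,D^+]=\pi(\Omega_\fg-\Omega_\fk)\otimes1-\sum_k\pi(W_k)\otimes\tau(W_k).
\]
On $\cM$ this operator equals $\pi(\Omega_\fg)-2\tau(\Omega_\fk)$.
\end{proposition}

\begin{proof}
From $\partial_iy_j=y_j\partial_i+\delta_{ij}$ we get
\[
[D^-,D^+]=-\sum_i\pi(Y_i)^2\otimes1-\sum_{i,j}\pi([Y_i,Y_j])\otimes y_j\partial_i .
\]
Moreover $[Y_i,Y_j]=\sum_k\langle[W_k,Y_i],Y_j\rangle W_k$ and $\tau(W_k)=\sum_{i,j}\langle[W_k,Y_i],Y_j\rangle\, y_j\partial_i$. This gives the first formula. On $K$-invariants, $\pi(W_k)\otimes1$ and $-1\otimes\tau(W_k)$ agree, which gives the second.
\end{proof}

This is the analogue, for our polarization, of the symplectic Parthasarathy formula of \cite{CLMP}. In Riemannian terms it is the known Weitzenb\"ock formula for symmetric forms \cite{HMS}. Its use in spectral rigidity goes back to Guillemin and Kazhdan \cite{GK}.

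\begin{corollary}\label{c:smooth}
There is a constant $C_m$, independent of $V$, such that
\begin{equation}\label{e:dirac}
\|D^+f\|^2\geq(\pi(\Omega_\fg)-C_m)\|f\|^2\qquad(f\in\cM^m).
\end{equation}
Consequently, a smooth symmetric form is potential if all its isotypic components are.
\end{corollary}

\begin{proof}
We have $\|D^+f\|^2=\|D^-f\|^2+\langle[D^-,D^+]f,f\rangle$, and $\tau(\Omega_\fk)$ is bounded on the polynomials of degree $m$. This proves \eqref{e:dirac}. Now suppose that the isotypic components of a smooth form $h$ are $h_V=D^+f_V$. By \eqref{e:dirac}, $\|f_V\|\leq\|h_V\|$ for all but finitely many $V$. So $\|f_V\|$ decays faster than any power of $\pi(\Omega_\fg)$. Hence $f=\sum f_V$ is smooth, and $D^+f=h$.
\end{proof}

\subsection{The kernel of $D^+$}
Define an $\cR$-linear graded map $\Xi=(\Xi_1,\dots,\Xi_r):\cM\to\cM^{\oplus r}$ by
\[
(\Xi_if)(y)=\pi(\nabla P_i(y))f(y).
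\]
Both $\ker\Xi$ and $\ker D^+$ consist of the $f$ with $f_\mu=0$ for all $\mu\neq0$. We denote this module by $\cK$. Its elements give the Killing tensors of $X$, and the next statement is close to Knop's work on collective functions \cite{Kn}.

\begin{proposition}\label{p:kernel}
The submodule $\cK$ is a direct summand of $\cM$, and $\cM/\cK$ is free. For regular $y$, the fibre of $\cK$ over $\chi(y)$ is the space of vectors of $\cM_y$ killed by $\fp_y$.
\end{proposition}

\begin{proof}
By Theorem \ref{t:KR}(3), the kernel of $\Xi$ on the fibre $\cM_y$ is the space of vectors killed by $\fp_y$. For regular $y\in\fa$ this is $V^L$. For $y=e$ it has dimension at most $\dim V^L$, by Lemma \ref{l:nilpotent}.

The locus in $\fa/W$ where this kernel has dimension greater than $\dim V^L$ is closed and stable under dilations. It does not contain the origin $\chi(e)$, so it is empty. Thus $\Xi$ has constant rank, and its kernel is a subbundle with the stated fibres. The quotient is graded and projective, hence free.
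\end{proof}

\subsection{The image of $D^+$}

\begin{theorem}\label{t:image}
For $h\in\cM$, the following are equivalent.
\begin{enumerate}
\item $h\in D^+\cM$.
\item $h_0=0$, and $h_\mu$ vanishes on $\mu^\perp$ for every $\mu\ne0$ that is not proportional to a root.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{e:Dplus}, (1) implies (2). Assume (2). The module $D^+\cM\simeq\cM/\cK$ is free; let $(b_i)$ be a basis. Put $\delta=\prod_{\beta\in\Phi}\beta\in\cR$. The open set $\{\delta\neq0\}$ of $\fp$ is the $K$-homogeneous bundle with fibre $\{a\in\fa:\delta(a)\neq0\}$ over $K/N_K(\fa)$. Therefore
\[
\cM[\delta^{-1}]=\bigl(V^M\otimes\CC[\fa][\delta^{-1}]\bigr)^W .
\]
By (2), $f=\sum_{\mu\neq0}h_\mu/\mu$ lies in this module, and $D^+f=h$. Hence $h=\sum c_ib_i$ with $c_i\in\cR[\delta^{-1}]$. It suffices to show that the $c_i$ are regular at one point of each component of the hypersurface $\{\delta=0\}$ of $\fa/W$.

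Such a component is the image of a wall $\beta^\perp$. Choose $s\in\beta^\perp$ such that every root or weight of $V$ vanishing at $s$ is a multiple of $\beta$. Let $y$ be a regular element with Jordan decomposition $y=s+n$; it exists by Theorem \ref{t:KR}(2). Then $n\neq0$, because $s$ is not regular, and $n$ commutes with $\beta^\perp$. Counting dimensions gives $\fp_y=\beta^\perp\oplus\CC n$. By the choice of $s$,
\[
\ker\pi(y)=\ker\pi(s)\cap\ker\pi(n)=V^{\fp_y}.
\]
By Proposition \ref{p:kernel}, the map $\cM/\cK\to\cM$ induced by $D^+$ is then injective on the fibre over $\chi(s)$. So it has a left inverse near $\chi(s)$. Applying this inverse to $h$ shows that the $c_i$ are regular there.
\end{proof}

\begin{corollary}\label{c:xray}
On a reduced symmetric space of compact type, a smooth symmetric form of any degree integrates to zero over all closed geodesics if and only if it is potential.
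\end{corollary}

\begin{proof}
A potential form is a derivative along the geodesic flow, so its integrals vanish. Conversely, the forms with vanishing integrals make up a closed $U$-invariant subspace. By Lemma \ref{l:translate}(2) and Theorem \ref{t:image}, their isotypic components are potential. Now apply Corollary \ref{c:smooth}.
\end{proof}

\section{Application to the Guillemin condition}

The Guillemin condition concerns only the weight $0$, whereas Theorem \ref{t:image} involves all weights. We shall go from the one to the other along root strings. Conditions of this kind at the walls also appear in generalizations of Chevalley's restriction theorem \cite{KNV}.

\subsection{The example of $\mathfrak{sl}_2$}
Take a basis $Z,H_+,H_-$ of $\fs=\mathfrak{sl}_2$ with
\[
[Z,H_\pm]=\pm H_\pm,\qquad [H_+,H_-]=\tfrac12Z,
\]
and put $H=H_++H_-$, which is conjugate to $Z$. For the pair $(\fs,\CC Z)$, the splitting of $H$ is the Dolbeault splitting of \cite[\S3.1]{CLMP}. We say that a vector in an $\fs$-module has \emph{level at most $j$} if it is a sum of eigenvectors of $Z$ with integer eigenvalues in $[-j,j]$. The operator $H$ raises the level by at most one.

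\begin{lemma}\label{l:gap}
Let $\ell\geq2$, and let $u$ be a vector of level at most $\ell-2$ in a finite-dimensional $\fs$-module. Suppose that $u$ is a sum of eigenvectors of $H$ whose eigenvalues $k$ satisfy $k\equiv\ell\pmod 2$ and $|k|\geq\ell$. Then $u=0$.
\end{lemma}

\begin{proof}
We may assume that the module is irreducible, with $H$-eigenvalues $-n,\dots,n$ for an integer $n\geq\ell$. Let $E$ be the sum of the eigenspaces with eigenvalue congruent to $\ell$ modulo $2$. It is the fixed space of the involution $(-1)^\ell\exp(\pi iH)$, which anticommutes with $Z$. Let $F_j\subset E$ be the subspace of vectors of level at most $j$. Then $F_j/F_{j-1}$ has dimension one for $1\leq j\leq n$, and $\dim F_0\leq1$. Let $v$ span the first non-zero space $F_{j_0}$.

The commutation relations imply that $H_+$ is injective on the $j$-eigenspace of $Z$ for $j<n$. Hence $H$ induces isomorphisms $F_j/F_{j-1}\to F_{j+1}/F_j$ for $j_0\leq j<n$, and
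\[
F_j=\{q(H)v:\deg q\leq j-j_0\}.
\]
In particular $v$ is cyclic for $H$ in $E$, so it has a non-zero component in every eigenspace of $H$ in $E$. Write $u=q(H)v$ with $\deg q\leq\ell-2$. The hypothesis forces $q$ to vanish at the $\ell-1$ points $2-\ell,4-\ell,\dots,\ell-2$. So $q=0$.
\end{proof}

\subsection{Root strings}

\begin{proposition}\label{p:string}
Let $h\in\cM$, $\mu\in Q$ and $\beta\in\Phi$, with $\ell=\langle\mu,\beta^\vee\rangle\geq2$. Assume that $h_\nu$ vanishes on $\nu^\perp$ for all $\nu\in Q$ with $|\nu|<|\mu|$.
\begin{enumerate}
\item If $\mu$ is proportional to $\beta$, then $h_\mu$ vanishes on $\mu^\perp$.
\item Otherwise, the restriction of $h_\mu$ to $\mu^\perp$ is divisible by $\beta^{\ell-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\alpha=\beta/2$. A real root vector for $\alpha$ in $\fk_0+i\fp_0$ and its image under $\theta$ generate a $\theta$-stable copy $\fs$ of $\mathfrak{sl}_2$, which commutes with $\beta^\perp$. Since $\alpha(\beta^\vee)=1$, we can choose its basis with $Z\in\fk$, $H_\pm\in\fp$ and $H=\beta^\vee$.

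Let $V'\subset V$ be the subspace on which $\beta^\perp$ acts by the restriction of $\mu$. It is an $\fs$-module. Let $h'$ be the component of $h$ in $V'$. A root is a primitive vector of $Q$, so
\[
h'(a)=\sum_{\nu\in\mu+\ZZ\beta}h_\nu(a)\qquad(a\in\fa),
\]
and the numbers $\nu(H)$ are distinct and congruent to $\ell$ modulo $2$.

Let $s\in\beta^\perp$. By equivariance, the coefficient of $t_+^it_-^j$ in $h'(s+t_+H_++t_-H_-)$ is an eigenvector of $Z$ with eigenvalue $i-j$. It follows that
\begin{equation}\label{e:level}
\text{the coefficient of $t^j$ in $h'(s+tH)$ has level at most $j$.}
\end{equation}

In case (1), the vector $h'(s)$ has level $0$. Its $H$-eigenvalues are even, and its component of eigenvalue $0$ is $h_0(s)=0$. Lemma \ref{l:gap}, used with $\ell=2$, gives $h'(s)=0$. As $\mu^\perp=\beta^\perp$, we are done.

In case (2), choose $s_1\in\beta^\perp$ with $\mu(s_1)=1$. For $s\in\beta^\perp\cap\mu^\perp$, write
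\[
h'(s+cs_1+tH)=\sum_{j,k}t^jc^k\,v_{jk}(s),\qquad u_d(s)=\sum_{j+k=d}(-\pi(H))^kv_{jk}(s).
\]
By \eqref{e:level}, $v_{jk}(s)$ has level at most $j$, so $u_d(s)$ has level at most $d$. For $\nu\in\mu+\ZZ\beta$, the hyperplane $\nu^\perp$ consists of the points $s-\nu(H)ts_1+tH$. On it we have
\begin{equation}\label{e:restrict}
h_\nu\bigl(s-\nu(H)ts_1+tH\bigr)=\sum_dt^d\,u_d(s)_\nu ,
\end{equation}
where the subscript denotes the component of weight $\nu$. If $|\nu(H)|<\ell$, then $|\nu|<|\mu|$ and the left side vanishes. Lemma \ref{l:gap} therefore gives $u_d=0$ for $d\leq\ell-2$. Now take $\nu=\mu$ in \eqref{e:restrict}, and note that $\beta=2t$.
\end{proof}

\subsection{Small weights}
Suppose that $\mu\in Q$ is non-zero and not proportional to a root. Let $N(\mu)$ be the degree of the least common multiple of the polynomials
\[
(\beta|_{\mu^\perp})^{\langle\mu,\beta^\vee\rangle-1},\qquad\beta\in\Phi,\quad\langle\mu,\beta^\vee\rangle\geq2 .
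\]
Two roots have proportional restrictions to $\mu^\perp$ exactly when they lie in a common plane with $\mu$. In type $A_r$, with the usual coordinates, we put
\[
\mu_*=(1,-2,1)\quad(r=2),\qquad\mu_*=(1,-1,-1,1,0,\dots,0)\quad(r\geq3).
\]

\begin{lemma}\label{l:count}
Let $\Phi$ be irreducible. Then $N(\mu)\geq2$. Moreover $N(\mu)\geq3$, unless $\Phi$ has type $A_r$ and $\mu\in\pm W\mu_*$.
\end{lemma}

\begin{proof}
Let $\ell$ be the maximum of $\langle\mu,\beta^\vee\rangle$ over $\Phi$. A non-zero element of $Q$ is never minuscule, so $\ell\geq2$. Since $N(\mu)\geq\ell-1$, we may assume $\ell\leq3$.

\smallskip
\emph{Simply laced case, $\ell=3$.} Normalize the roots to have square length $2$, and choose a root $\beta$ with $\langle\mu,\beta\rangle=3$. The roots $\gamma$ with $\langle\gamma,\beta\rangle=1$ form $\mathsf h-2$ pairs $\{\gamma,\beta-\gamma\}$, where $\mathsf h$ is the Coxeter number. These pairs span distinct planes through $\beta$, and at most one of the planes contains $\mu$. One member of each pair has inner product at least $2$ with $\mu$. So $N(\mu)\geq2+1$ if $\mathsf h\geq4$. The remaining case is $A_2$, where $\mu\in\pm W\mu_*$ and $N(\mu)=2$.

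\smallskip
\emph{Simply laced case, $\ell=2$.} Let $S$ be the set of roots $\gamma$ with $\langle\mu,\gamma\rangle=2$. We claim that $\mu$ is a sum of mutually orthogonal elements of $S$. Suppose that $\beta_1,\dots,\beta_j\in S$ are mutually orthogonal and that $\mu'=\mu-\sum\beta_i\neq0$. Then $\mu'$ is orthogonal to the $\beta_i$, and some root $\gamma$ has $\langle\mu',\gamma\rangle\geq2$. After reflecting $\gamma$ in the $\beta_i$ we may assume $\langle\beta_i,\gamma\rangle\geq0$ for all $i$. As $\langle\mu,\gamma\rangle\leq2$, the root $\gamma$ lies in $S$ and is orthogonal to all the $\beta_i$. The claim follows by induction.

So $\mu=\beta_1+\dots+\beta_k$, with $k\geq2$. If $k\geq3$, then $\beta_1,\beta_2,\beta_3$ have pairwise non-proportional restrictions to $\mu^\perp$. If $k=2$, then $N(\mu)$ is the number of ways of writing $\mu$ as a sum of two roots. In type $A_r$ we have $\mu\in W\mu_*$, and there are two ways. In types $D$ and $E$, any two orthogonal roots lie in a subsystem of type $D_4$. This is clear in type $D$, and in type $E$ the Weyl group is transitive on such pairs. Within $D_4$ there are already three ways.

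\smallskip
\emph{Remaining cases.} We take $\mu$ dominant and use Bourbaki's coordinates.

In type $B_r$, $r\geq2$, the bound $\ell\leq3$ gives $\mu=e_1+\dots+e_k$ with $k\geq3$. The roots $e_1,e_2,e_3$ show that $N(\mu)\geq3$.

In type $C_r$, $r\geq3$, there are two possibilities. If $\mu=e_1+\dots+e_k$ with $k\geq4$, use the roots $e_1+e_2$, $e_1+e_3$, $e_2+e_3$. If $\mu=2e_1+e_2+\dots+e_k$ with $k\geq3$, the roots $e_1+e_2$ and $2e_1$ contribute $2$ and $1$.

In type $F_4$, the only possibility is $\mu=\frac12(3,1,1,1)$. The roots $e_1$ and $e_1+e_2$ contribute $2$ and $1$.

In type $G_2$, both fundamental weights are roots, so $\mu$ is regular and $\ell\geq5$.
\end{proof}

\begin{corollary}\label{c:induction}
Let $X$ be irreducible, and let $h\in\cM^m$ with $m\leq2$ and $h_0=0$. If $m=2$ and $\Phi$ has type $A_r$ with $r\geq2$, assume in addition that $h_\mu$ vanishes on $\mu^\perp$ for $\mu=\pm\mu_*$. Then $h\in D^+\cM$.
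\end{corollary}

\begin{proof}
We show by induction on $|\mu|$ that $h_\mu$ vanishes on $\mu^\perp$. This holds for $\mu=0$. For $\mu$ proportional to a root it follows from Proposition \ref{p:string}(1). For any other $\mu$, Proposition \ref{p:string}(2) shows that $h_\mu|_{\mu^\perp}$, which has degree $m$, is divisible by a polynomial of degree $N(\mu)$. So it vanishes if $N(\mu)>m$. By Lemma \ref{l:count}, this leaves only $m=2$ and $\mu\in\pm W\mu_*$. That case is covered by the hypothesis and the $N_K(\fa)$-equivariance of $h$. We conclude by Theorem \ref{t:image}.
\end{proof}

\subsection{Rigidity in the sense of Guillemin}

\begin{theorem}\label{t:guillemin}
Let $X$ be an irreducible symmetric space of compact type, not necessarily reduced. The following are equivalent.
\begin{enumerate}
\item $X$ is rigid in the sense of Guillemin.
\item $X$ is reduced, and its restricted root system is not of type $A_r$ with $r\geq2$.
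\end{enumerate}
Moreover, on every irreducible reduced space, a $1$-form satisfying the Guillemin condition is exact.
\end{theorem}

\begin{proof}
The forms satisfying the Guillemin condition make up a closed $U$-invariant subspace. So (2) implies (1) by Lemma \ref{l:translate}(1) and Corollaries \ref{c:induction} and \ref{c:smooth}. The statement on $1$-forms follows in the same way.

The converse is due in substance to Grinberg and to Gasqui and Goldschmidt; here is a short proof. Suppose that $X\to\bar X$ is a proper cover of the reduced space. Every element of $\pi_1(\bar X)$ is represented by a geodesic loop, and hence by a loop in a fixed maximal flat torus. So the preimage of a maximal flat torus is connected, and is a maximal flat torus of $X$. Therefore $\varphi g_0$ satisfies the Guillemin condition whenever the function $\varphi$ sums to zero on each fibre. Such functions form an infinite-dimensional space, while the conformal vector fields form a finite-dimensional one. Hence $X$ is not rigid.

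Now let $X$ be reduced, of type $A_r$ with $r\geq2$. Let $P\in\cR$ restrict to $\sum t_i^3$ on $\fa$. By the Cartan--Helgason theorem there is a representation $V$ with a $K$-fixed vector $v$ whose component $v_{\mu_*}$ is non-zero and of extremal weight. Put
\begin{equation}\label{e:cubic}
h(y)=\pi(\nabla P(y))v .
\end{equation}
Then $h\in\cM^2$, and $h_\mu(t)$ is a fixed non-zero multiple of $(\sum_i\mu_it_i^2)\,v_\mu$. Thus $h_0=0$. But $h_{\mu_*}$ does not vanish at the point $(1,0,-1)$, respectively $(1,0,0,-1,0,\dots,0)$, of $\mu_*^\perp$. By \eqref{e:Dplus}, $h$ is not potential.
\end{proof}

\section{Guillemin rigidity versus spectral rigidity}

In this section $X$ is irreducible and reduced. We write $\Delta_g$ for the non-negative Laplacian of a metric $g$ on functions. Sobolev norms are taken with respect to $g_0$.

\subsection{The first variation}
Let $h$ be a symmetric $2$-form of class $L^2$. For eigenfunctions $\varphi,\psi$ of $\Delta_{g_0}$ with the same eigenvalue $E$, put
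\[
B_h(\varphi,\psi)=\int_X\Bigl(-h(\nabla\varphi,\nabla\bar\psi)+\tfrac12(\tr h)\bigl(g_0(\nabla\varphi,\nabla\bar\psi)-E\varphi\bar\psi\bigr)\Bigr)dv .
\]
We call $h$ \emph{null} if $B_h$ vanishes on every eigenspace. The null forms make up a closed $U$-invariant subspace of $L^2$.

\begin{lemma}\label{l:variation}
Fix $\varphi$ and $\psi$. If $g=g_0+h$ is isospectral to $g_0$ and $h$ is small in $C^1$, then $|B_h(\varphi,\psi)|\leq C\|h\|_{H^1}^2$.
\end{lemma}

\begin{proof}
The functions $(\Delta_g-E)\varphi$ and $(\Delta_g-E)\psi$ have $L^2$-norm $O(\|h\|_{H^1})$. Write $\psi=\psi'+\psi''$, with $\psi'\in\ker(\Delta_g-E)$ and $\psi''$ orthogonal to this kernel in $L^2(g)$. The distance from $E$ to the rest of the spectrum is the same for $g$ as for $g_0$, so $\|\psi''\|_{L^2}=O(\|h\|_{H^1})$. Hence
\[
\langle(\Delta_g-E)\varphi,\psi\rangle_{L^2(g)}=\langle(\Delta_g-E)\varphi,\psi''\rangle_{L^2(g)}=O(\|h\|_{H^1}^2).
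\]
The left side equals $\int(g^{-1}(d\varphi,d\bar\psi)-E\varphi\bar\psi)\,dv_g$, which is $B_h(\varphi,\psi)+O(\|h\|_{L^2}^2)$.
\end{proof}

\subsection{Resonant weights}
By the Cartan--Helgason theorem \cite{He,Tak}, each dominant $\lambda\in Q$ is the highest weight of a spherical representation. The corresponding eigenvalue is $E_\lambda=|\lambda+\rho|^2-|\rho|^2$. Let $\fn^-$ be the sum of the negative restricted root spaces. This representation contains a function $\varphi_\lambda$ whose holomorphic extension to $G/K$ satisfies
\[
\varphi_\lambda(nma\cdot o)=a^\lambda\qquad(n\in\exp\fn^-,\ m\in M,\ a\in A).
\]
These points are dense in $G/K$, so $\varphi_\lambda\varphi_{\lambda'}=\varphi_{\lambda+\lambda'}$. Define $a_\lambda\in\fa_0$ by $\lambda=i\langle a_\lambda,\cdot\rangle$. The following fact is standard.

\begin{lemma}\label{l:max}
If $\lambda$ is regular and dominant, then $|\varphi_\lambda|$ attains its maximum on $X$ exactly on $T$. On $T$ we have $\nabla\varphi_\lambda=i\varphi_\lambda a_\lambda$, where $a_\lambda$ is viewed as a parallel vector field.
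\end{lemma}

\begin{proof}
Let $x\cdot o$ be a maximum point, with $x\in U$. For $Y\in\fg$, let $\eta(Y)$ be the logarithmic derivative of $\varphi_\lambda$ at this point along the vector field generated by $Y$. Then $\eta$ vanishes on $\fn^-+\operatorname{Lie}M$, equals $\lambda$ on $\fa$, and is purely imaginary on $\fu$. Conjugation with respect to $\fu$ exchanges the positive and negative root spaces, so $\eta=i\langle a_\lambda,\cdot\rangle$ on $\fg$.

As $\eta$ vanishes on $\operatorname{Ad}(x)\fk$, we get $\operatorname{Ad}(x^{-1})a_\lambda\in\fp_0$. After multiplying $x$ on the right by an element of $K_0$, we may assume that this vector lies in the same closed chamber of $\fa_0$ as $a_\lambda$. That chamber lies in a closed Weyl chamber of $\fu$, so the two vectors are equal. Thus $x\in L\cap U$, and $x\cdot o\in T$. Finally, $|\varphi_\lambda|$ is constant on $T$, and the formula for $\eta$ gives the gradient.
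\end{proof}

The case $\mu=0$ of the next proposition is Guillemin's theorem \cite{Gu}.

\begin{proposition}\label{p:resonance}
Let $h\in\cM^2$ be such that all the forms $h^\xi$ are null. Let $\mu\in Q$ be orthogonal to $\rho$, and suppose that $2\langle\lambda_0,\mu\rangle+|\mu|^2=0$ for some $\lambda_0\in Q$. Then $h_{-\mu}$ vanishes on $\mu^\perp$.
\end{proposition}

\begin{proof}
The element $4\rho\in Q$ is regular and dominant. Adding a multiple of it to $\lambda_0$, we may assume that $\lambda_0$ and $\lambda_0+\mu$ are dominant. Let $\lambda\in Q$ be regular, dominant and orthogonal to $\mu$. For every $n\ge1$, the functions
\[
\varphi^{(n)}=\varphi_{\lambda_0+\mu}\,\varphi_\lambda^n,\qquad\psi^{(n)}=\varphi_{\lambda_0}\,\varphi_\lambda^n
\]
have the same eigenvalue, and it is asymptotic to $n^2|\lambda|^2$.

The probability measures proportional to $|\varphi_\lambda|^{2n-2}dv$ are invariant under $\exp\fa_0$. By Lemma \ref{l:max} they concentrate on $T$, so they converge to its Haar measure. Divide the equation $B_{h^\xi}(\varphi^{(n)},\psi^{(n)})=0$ by $n^2\int|\varphi_\lambda|^{2n-2}dv$, and let $n\to\infty$. The trace term disappears, since $|\nabla\varphi_\lambda|^2=|\lambda|^2|\varphi_\lambda|^2$ on $T$. What remains is
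\[
0=\int_Th^\xi(a_\lambda,a_\lambda)\,\varphi_{\lambda_0+\mu}\,\bar\varphi_{\lambda_0}=\langle\xi,h_{-\mu}(a_\lambda)\rangle .
\]
Since $\mu$ is orthogonal to $\rho$, the vectors $a_\lambda$ obtained in this way are Zariski dense in $\mu^\perp$.
\end{proof}

\begin{theorem}\label{t:infinitesimal}
On an irreducible reduced space, the isotypic components of a null form are potential. In particular, if $(g_t)$ is a smooth isospectral deformation of $g_0$, then its derivative at $t=0$ is a Lie derivative of $g_0$.
\end{theorem}

\begin{proof}
Let $h\in\cM^2$ be such that all the $h^\xi$ are null. Proposition \ref{p:resonance} with $\mu=\lambda_0=0$ gives $h_0=0$. In type $A_r$, $r\geq2$, the vector $\rho$ is proportional to $(r,r-2,\dots,-r)$, so it is orthogonal to $\mu_*$. Also $2\langle\lambda_0,\mu_*\rangle+|\mu_*|^2=0$ for $\lambda_0=(-1,1,0,\dots,0)$. The proposition therefore applies to $\pm\mu_*$, with $\pm\lambda_0$. In all cases, $h$ is potential by Corollary \ref{c:induction}.

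The derivative of an isospectral deformation is null by Lemma \ref{l:variation}. So the second assertion follows from the first and Corollary \ref{c:smooth}.
\end{proof}

\subsection{Spectral isolation}
To pass from the infinitesimal statement to the local one, we obtain compactness from a heat invariant. This device is due to Kuwabara \cite{Ku} and Sharafutdinov \cite{Sh}.

\begin{theorem}\label{t:isolated}
Let $(X,g_0)$ be an irreducible reduced symmetric space of compact type. There is a neighbourhood of $g_0$, in the $C^\infty$ topology on all metrics on $X$, in which every metric isospectral to $g_0$ is isometric to $g_0$.
\end{theorem}

\begin{proof}
Otherwise there are metrics converging to $g_0$ that are isospectral but not isometric to it. By Ebin's slice theorem in its affine form \cite{Eb,Vi}, after pulling back by diffeomorphisms we may write them as $g_0+h_j$, where
\[
h_j\neq0,\qquad D^-h_j=0,\qquad h_j\to0\ \text{ in }C^3 .
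\]
For any constant $c$, the functional
\[
\mathcal F(g)=\int_X\bigl(5\,\mathrm{scal}^2-2|\mathrm{Ric}|^2+2|\mathrm{Rm}|^2\bigr)dv_g-c\operatorname{vol}(g)
\]
is a combination of heat coefficients, and hence a spectral invariant \cite{Gi}. Its gradient at $g_0$ is $U$-invariant, so by irreducibility it is a multiple of $g_0$. We choose $c$ so that the gradient vanishes. The integrand is a smooth function of the $2$-jet of $g$. Taylor's formula therefore gives
\begin{equation}\label{e:taylor}
0=\mathcal F(g_0+h_j)-\mathcal F(g_0)=\mathcal F_2(h_j)+O\bigl(\|h_j\|_{C^2}\|h_j\|_{H^2}^2\bigr),
\end{equation}
where $\mathcal F_2$ is a quadratic form in $h$ and its first two derivatives.

The curvature is linear in the second derivatives of $g$. So the principal symbol of $\mathcal F_2$ is obtained by inserting the symbols of the linearized curvatures in the integrand. Take a unit vector $\zeta$ and a symmetric tensor $h$ with $h(\zeta,\cdot)=0$. The symbols of the linearizations of $\mathrm{scal}$, $\mathrm{Ric}$ and $\mathrm{Rm}$ have squared norms
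\[
(\tr h)^2,\qquad\tfrac14\bigl(|h|^2+(\tr h)^2\bigr),\qquad|h|^2 .
\]
The symbol of $\mathcal F_2$ on such $h$ is thus $\frac32|h|^2+\frac92(\tr h)^2$. It follows that $\mathcal F_2(h)+C_0\|\nabla D^-h\|_{L^2}^2$ has positive definite symbol for large $C_0$. By G\aa rding's inequality, there are constants $c_1,C_1>0$ such that
\[
\mathcal F_2(h)\geq c_1\|h\|_{H^2}^2-C_1\|h\|_{L^2}^2\qquad\text{whenever }D^-h=0 .
\]
Together with \eqref{e:taylor}, this gives $\|h_j\|_{H^2}\leq C\|h_j\|_{L^2}$ for large $j$.

By Rellich's theorem, a subsequence of $h_j/\|h_j\|_{L^2}$ converges in $L^2$ to a form $k$ with $\|k\|_{L^2}=1$ and $D^-k=0$. By Lemma \ref{l:variation}, $B_{h_j}(\varphi,\psi)=O(\|h_j\|_{L^2}^2)$, so $k$ is null. By Theorem \ref{t:infinitesimal}, each isotypic component of $k$ lies in the image of $D^+$. It also lies in the kernel of the adjoint $D^-$, so it is zero. Hence $k=0$, a contradiction.
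\end{proof}

\begin{example}
Let $X$ be the group $PU(3)$ with a bi-invariant metric. Its restricted root system has type $A_2$, and the forms given by \eqref{e:cubic} satisfy the Guillemin condition without being Lie derivatives. The highest weights
\[
(n-1,1,-n)\qquad\text{and}\qquad(n,-1,1-n),\qquad n\geq2,
\]
differ by $\mu_*$. They belong to dual representations, so they have the same Laplace eigenvalue. The proof of Proposition \ref{p:resonance} shows that, for suitable $\xi$ and large $n$, the form $h^\xi$ couples these two representations at first order. So the Guillemin condition is strictly weaker than first-order isospectrality on this space.
\end{example}

\begin{remark}\label{r:covers}
Theorem \ref{t:infinitesimal} needs the hypothesis that $X$ is reduced. On a round sphere, every form that is odd under the antipodal map is null. The sphere is nevertheless spectrally isolated \cite{Ta}. Whether Theorem \ref{t:isolated} holds for all irreducible spaces that are not reduced, such as $SU(n)$, is not decided by the first-order argument given here.
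\end{remark}

\end{document}
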